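\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calP}{\mathcal{P}}

\title{On the fluctuations of directed last-passage percolation\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the fluctuation exponent of directed last-passage percolation on Poisson points with quadratic step cost tends to zero as the dimension tends to infinity: in dimension $d+1$, the fluctuation and wandering exponents are at most $O(d^{-1/13})$ and $\frac12+O(d^{-1/13})$.
\end{abstract}

\section{Introduction}

Scatter weighted points in space-time, and look for the path moving forward in time whose total weight is largest. For paths of length $n$, this weight is expected to fluctuate on a scale $n^\chi$ and the path to wander on a scale $n^\xi$, with exponents depending only on the dimension. It has long been predicted that $\chi$ and $\xi$ approach $0$ and $1/2$ as the dimension grows. We prove the corresponding upper bounds for a Poissonian model.

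To define it, let $\calP_1,\calP_2,\dots$ be independent Poisson processes of intensity $\rho>0$ in $\bbR^d$, called {\em layers}. The points $x\in\calP_t$ carry iid {\em weights} $\omega_{t,x}\in[0,1]$. A {\em path of length $n$} is a sequence $\pi=(\pi_0,\dots,\pi_{n+1})$ in $\bbR^d$ with $\pi_t\in\calP_t$ for $1\le t\le n$. Its {\em weight} is
$$W_\pi=\sum_{t=1}^n\omega_{t,\pi_t}-\frac12\sum_{t=0}^n|\pi_{t+1}-\pi_t|^2 .$$
Let $W^{(n)}_{\rm max}$ be the largest weight of a path with $\pi_0=\pi_{n+1}=0$, and let $\gamma$ be the almost surely unique path achieving it. Set
$$\alpha=\alpha(d):=20/\lfloor d^{1/13}\rfloor .$$

\begin{theorem}\label{thm:1}
There is an absolute constant $d_0$ with the following property. For every $d\ge d_0$, every $\rho>0$ and every law of the weights on $[0,1]$, there exist $g\in\bbR$ and $C<\infty$ such that for all $n\ge2$,
$${\rm Var}\big(W^{(n)}_{\rm max}\big)\le Cn^{2\alpha},\qquad
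\bbE\big[\max_t|\gamma_t|^2\big]\le Cn^{1+\alpha},\qquad
\big|\bbE W^{(n)}_{\rm max}-gn\big|\le Cn^\alpha\log n .$$
\end{theorem}

The weights may take finitely many values, or even be constant. The result is asymptotic in the dimension: our $d_0$ is very large, and the power $1/13$ has not been optimized.

The exponents $\chi$ and $\xi$ are those of the Kardar--Parisi--Zhang universality class \cite{KPZ}. For $d=1$, one has $\chi=1/3$ in exactly solvable models \cite{BDJ,Joh}. For large $d$, the predictions come from the model on a tree \cite{DS} and from simulations, see e.g.~\cite{KK}; the competing conjectures are discussed in \cite{NP,ADH}. For $d\ge2$, the best published variance bounds that we know for models of this kind are Kesten's $O(n)$ \cite{Kes} and its improvement to $O(n/\log n)$ by Benjamini, Kalai and Schramm \cite{BKS} (see \cite{Gra} for the directed case). They give $\chi\le1/2$, however large $d$ is. With constant weights, our model is the quadratic case of the ground state problem of Comets, Fukushima, Nakajima and Yoshida \cite{CFNY}. A continuous-time relative describes the Burgers equation with Poissonian forcing \cite{BCK}.

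Our starting point is the theorem of Duminil-Copin, Kesten, Nazarov, Peres and Sidoravicius \cite{DKNPS}, who obtain exponentially many maximal paths on the lattice by comparing an environment with a large family of modified ones. Their paths differ from each other only locally. Fluctuations are governed by the macroscopic version of their question: how close to maximal can two {\em disjoint} paths be? We bound this quantity along with the fluctuations, uniformly over boundary conditions.

A {\em boundary condition} is a pair of functions $f,h:\bbR^d\to[-\infty,\infty)$, each of which is finite exactly on a non-empty locally finite set and is bounded above by $C-c|x|^2$ for some $C,c>0$. When a boundary condition is given, we include the term $f(\pi_0)+h(\pi_{n+1})$ in $W_\pi$, and write $H:=\max_\pi W_\pi$. The {\em gap} of an interval $I\subset\{1,\dots,n\}$ is
$$\Gamma_I:=2H-\max\{W_\pi+W_{\pi'}:\ \pi_t\ne\pi'_t\text{ for every }t\in I\}\ \ge0 ,$$
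and $\Gamma:=\Gamma_{\{1,\dots,n\}}$. The analogous quantity in the directed landscape is the disjointness gap of \cite{DP}.

\begin{theorem}\label{thm:2}
In the setting of Theorem~\ref{thm:1}, there exists $C<\infty$ such that for every $n\ge1$ and every boundary condition,
$$\|\Gamma\|_4\le Cn^\alpha,\qquad \|H-\bbE H\|_4\le Cn^\alpha,\qquad
\bbE\exp\Big(\frac{H-\bbE H}{Cn^\alpha}\Big)\le C .$$
\end{theorem}

The proof is an induction on $n$. We modify the environment by translating each layer by its own vector. This preserves its law and bends every path, and it can be done in $d$ directions. Suppose that $\log\bbE e^{\lambda(H-\bbE H)}$ is much smaller than $d$. We argue in two steps.

\smallskip
\noindent 1.~The squared bending of a nearly maximal path is at most about $d/\lambda$, since otherwise straightening the path would produce a large value of $H$ too easily.

\noindent 2.~Under the measure tilted by $e^{\mu H}$, a maximal path without disjoint competitors can be bent freely, so that its squared bending is about $d/\mu$.
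\smallskip

For $\mu$ slightly smaller than $\lambda$, these two statements force the gap to be small. The BK inequality then gives a bound on $\log\bbE e^{\mu(H-\bbE H)}$ which is half of the bound we started from. We may thus double $n$ while losing only a factor $2^{-\alpha}$ in $\lambda$.

Invariance under these translations is the statistical tilt symmetry of \cite{SVBO}. Deducing concentration from two nearly optimal disjoint alternatives is an idea of Dekking and Host \cite{DH}, and a related comparison gives $\chi\le2\xi-1$ in \cite{Cha}. The new ingredients are the exact form of Step 2 (Lemma~\ref{lem:equi}) and the induction built on it.

The exact symmetry is essential to the argument. We do not prove the theorem for the nearest-neighbor lattice model of \cite{DKNPS}, although we expect it to hold there too.

\paragraph{Notation} We write $|\cdot|$ for the Euclidean norm, $e_1,\dots,e_d$ for the coordinate vectors, $x^i$ for the $i$-th coordinate of $x$, and $\|\cdot\|_p$ for the norm of $L^p(\bbP)$. The whole environment (points and weights) is denoted by $\omega$. Constants $C,c$ may depend on $d$, $\rho$ and the law of the weights, and may change from line to line. For $\mu\ge0$, let $\bbP_\mu$ be the measure with density $e^{\mu H}/\bbE e^{\mu H}$, and $\bbE_\mu$ its expectation.

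For fixed $n,f,h$, one has $W_\pi\le C'-c'\max_t|\pi_t|^2$ with deterministic $C',c'>0$. Hence $H$ is bounded above, and only finitely many paths have weight above a given level. Using the two points of each layer closest to the origin, one sees that $H$ and $\Gamma$ have all moments. So does the largest value of $\max_t|\pi_t|$ among paths of weight at least $H-\Gamma$. This justifies all the integrations below. For $n\ge2$, the weights of two distinct paths differ by a non-constant polynomial in the positions of their Poisson points, so that the maximal path is almost surely unique. We always call it $\gamma$.

\paragraph{Organization of the paper} Section~2 relates gaps to fluctuations, carries out Step 1, deduces Theorem~\ref{thm:1} from Theorem~\ref{thm:2}, and proves the principle behind Step 2. Section~3 contains the induction.

\section{Preliminaries}

Fix $p\ge4$, to be chosen in Section~3. For $\lambda\ge0$ and paths of length $n$, define
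$$U_n:=\sup_{f,h}\|\Gamma\|_p,\qquad \Psi_n(\lambda):=\sup_{f,h}\,\log\bbE e^{\lambda(H-\bbE H)},$$
where the suprema run over all boundary conditions. The function $\Psi_n$ is convex and vanishes at $0$, so that
\begin{equation}\label{eq:convex}
\Psi_n(\mu)\le(\mu/\lambda)\,\Psi_n(\lambda)\qquad\text{for }0<\mu\le\lambda .
\end{equation}

We will repeatedly condition on the layers outside an interval $I=\{a+1,\dots,a+s\}$. Let $f'(x)$ be the best weight of the part of a path up to time $a$, given $\pi_a=x$, and $h'(x)$ the best weight of the part from time $a+s+1$ on, given $\pi_{a+s+1}=x$. Then $(f',h')$ is a boundary condition, and $H$ and $\Gamma_I$ are the maximal weight and the gap of the corresponding problem of length $s$. Under $\bbP_\mu$, the conditional law of the layers in $I$ is the tilted measure of this smaller problem, with the same $\mu$.

\subsection{Gaps control fluctuations}

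We begin by showing that pairs of disjoint paths can be glued.

\begin{proposition}\label{prop:menger}
For every partition of $\{1,\dots,n\}$ into intervals $I_1,\dots,I_m$, one has $\Gamma\le\Gamma_{I_1}+\dots+\Gamma_{I_m}$.
\end{proposition}

\begin{proof}
Consider the directed graph made of a source, the points of the $n$ layers and a sink, with all edges between consecutive levels. Give its edges weights $w$ so that the weight of a path from source to sink is $W_\pi$, optimized over $\pi_0$ and $\pi_{n+1}$. Let $V(v)$ be the best weight from $v$ to the sink, and define the {\em cost} of an edge $(v,v')$ as $V(v)-w(v,v')-V(v')\ge0$. The costs along a path add up to $H-W_\pi$.

For each $j$, pick a pair of paths achieving $\Gamma_{I_j}$, and let $G$ be the union of these $2m$ paths. The edges of $G$ have total cost at most $\sum_j\Gamma_{I_j}$. No single point separates the source from the sink in $G$, since a point with time in $I_j$ is avoided by one path of the $j$-th pair. By Menger's theorem, $G$ contains two paths with no common Poisson point. They share no edge, so that their total cost is at most $\sum_j\Gamma_{I_j}$.
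\end{proof}

\begin{proposition}\label{prop:sub}
One has $U_{n+n'}\le U_n+U_{n'}$ and $\Psi_{n+n'}\le\Psi_n+\Psi_{n'}$. Moreover, $U_1<\infty$ and $\Psi_1(\lambda)\le C\lambda$.
\end{proposition}

\begin{proof}
The first inequality follows from Proposition~\ref{prop:menger} and conditioning. For the second, let $\bbE'$ and $\bbE''$ average over the first $n$ and the last $n'$ layers respectively, and write
$$H-\bbE H=(H-\bbE''H)+\bbE''[H-\bbE'H].$$
Given the first $n$ layers, the Laplace transform of the first term is at most $e^{\Psi_{n'}(\lambda)}$. The second term depends only on those layers, and its Laplace transform is at most $e^{\Psi_n(\lambda)}$ by Jensen's inequality.

For $n=1$, let $(y,z)$ maximize $f(y)+h(z)-|y-z|^2/4$, with value $b$. Every path has weight at most $b+1$, and the path $(y,x,z)$ has weight at least $b-|x-\frac{y+z}2|^2$. If $R$ is the distance from $\frac{y+z}2$ to the second closest point of $\calP_1$, then $\Gamma\le1+R^2$ and $H-\bbE H\le1+\bbE R^2$. The law of $R$ does not depend on $(f,h)$ and has all moments.
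\end{proof}

We use the BK inequality for marked Poisson processes \cite{vdB}: the probability that two increasing events depending on a bounded region are witnessed by disjoint sets of points is at most the product of their probabilities. If $H-\Gamma\ge s$, then two paths without common Poisson point both have weight at least $s$. Restricting paths to a ball and letting its radius tend to infinity, we find that
\begin{equation}\label{eq:BK}
\bbP(H-\Gamma\ge s)\le\bbP(H\ge s)^2\qquad\text{for every }s\in\bbR .
\end{equation}
In other words, $H-\Gamma$ is stochastically dominated by $\min\{H,H'\}$, where $H'$ is an independent copy of $H$.

\begin{proposition}\label{prop:BK}
For every boundary condition, $\|H-\bbE H\|_p\le10p\,\|\Gamma\|_p$.
\end{proposition}

\begin{proof}
Let $M$ be a median of $H$. For $s>0$, \eqref{eq:BK} gives
$$\bbP(H-\Gamma\ge M+s)\le\tfrac12\bbP(H\ge M+s),\qquad
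\bbP(H-\Gamma<M-s)\ge\tfrac32\bbP(H<M-s).$$
Integrating against $ps^{p-1}ds$ and using the triangle inequality, we get
\begin{align*}
\|(H-M)_+\|_p&\le2^{-1/p}\|(H-M)_+\|_p+\|\Gamma\|_p,\\
(3/2)^{1/p}\|(M-H)_+\|_p&\le\|(M-H)_+\|_p+\|\Gamma\|_p .
\end{align*}
Since $1-2^{-1/p}\ge\frac1{2p}$ and $(3/2)^{1/p}-1\ge\frac1{3p}$, it follows that $\|H-M\|_p\le5p\|\Gamma\|_p$. Replacing $M$ by $\bbE H$ costs at most a factor $2$.
\end{proof}

\subsection{Nearly maximal paths bend little}

A {\em profile} is a function $\varphi:\{0,\dots,n+1\}\to\bbR$ vanishing at $0$ and $n+1$. Set
$$\langle\varphi,\varphi'\rangle:=\sum_{t=0}^n(\varphi_{t+1}-\varphi_t)(\varphi'_{t+1}-\varphi'_t),\qquad
X_\varphi(\pi):=\sum_{t=0}^n(\varphi_{t+1}-\varphi_t)(\pi_{t+1}-\pi_t)\in\bbR^d .$$
We call $X_\varphi(\pi)$ the {\em bending} of $\pi$, and say that $\varphi$ is {\em normalized} if $\langle\varphi,\varphi\rangle=1$.

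For $\varphi$ normalized and $u\in\bbR^d$, let $\tau_{\varphi,u}\,\omega$ be the environment in which the layer $t$ is translated, with its weights, by $\varphi_tu$. It has the same law as $\omega$. A path $\pi$ of $\omega$ becomes the path $\pi+\varphi u$, whose weight in the new environment is
\begin{equation}\label{eq:shear}
W_\pi-u\cdot X_\varphi(\pi)-\tfrac12|u|^2 .
\end{equation}

\begin{proposition}\label{prop:bend}
For every normalized profile $\varphi$, every $\lambda>0$ and every $\kappa\in(0,1)$,
$$\bbE\exp\Big(\lambda\max_\pi\big[W_\pi+\tfrac\kappa2|X_\varphi(\pi)|^2\big]\Big)\le(1-\kappa)^{-d/2}\,\bbE e^{\lambda H}.$$
\end{proposition}

\begin{proof}
Let $\nu$ be the centered Gaussian law on $\bbR^d$ with covariance $(\kappa/\lambda)\,{\rm Id}$. For every path $\pi$, \eqref{eq:shear} implies that
$$e^{\lambda(W_\pi+\frac\kappa2|X_\varphi(\pi)|^2)}=\int e^{\lambda(W_\pi-u\cdot X_\varphi(\pi))}\nu(du)\le\int e^{\lambda H(\tau_{\varphi,u}\omega)}e^{\lambda|u|^2/2}\,\nu(du).$$
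The right-hand side does not depend on $\pi$, and its mean is $(1-\kappa)^{-d/2}\bbE e^{\lambda H}$.
\end{proof}

\subsection{From Theorem~\ref{thm:2} to Theorem~\ref{thm:1}}

Take $f=h$ equal to $0$ at the origin and to $-\infty$ elsewhere, so that $H=W^{(n)}_{\rm max}$. The variance bound is then part of Theorem~\ref{thm:2}.

Next, apply Proposition~\ref{prop:bend} with $\kappa=1/2$ and $\lambda=1/(Cn^\alpha)$. It gives
$$\bbE\exp\big(\lambda[H-\bbE H+\tfrac14|X_\varphi(\gamma)|^2]\big)\le C$$
for every normalized $\varphi$. Since $\|H-\bbE H\|_4\le Cn^\alpha$, we deduce that $\bbE|X_\varphi(\gamma)|^8\le Cn^{4\alpha}$. For $s<t$, the profile $\varphi$ with increments ${\bf 1}_{[s,t)}-\frac{t-s}{n+1}$ satisfies $\langle\varphi,\varphi\rangle\le t-s$ and $X_\varphi(\gamma)=\gamma_t-\gamma_s$. Therefore
$$\bbE|\gamma_t-\gamma_s|^8\le C(t-s)^4n^{4\alpha},$$
and Kolmogorov's chaining criterion yields $\bbE\max_t|\gamma_t|^8\le Cn^{4+4\alpha}$. This proves the second bound.

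For the third, we use a doubling argument in the spirit of \cite{Ale}. Let $G_N(x)$ be the maximal weight of a path with $N$ steps from $0$ to $x$, and $a_N:=\bbE G_N(0)=\bbE W_{\rm max}^{(N-1)}$. Translating the layer $t$ by $tx/N$ shows that $G_N(x)$ has the law of $G_N(0)-|x|^2/(2N)$. Going through the point of $\calP_N$ closest to the origin, we get $a_{N+N'}\ge a_N+a_{N'}-C$. Since $a_N\le N$, the ratio $a_N/N$ has a finite limit $g$, and $a_N\le gN+C$. On the other hand, summing over the points of $\calP_N$ gives
$$e^{\lambda a_{2N}}\le\bbE e^{\lambda G_{2N}(0)}\le\rho\,e^\lambda\big(\bbE e^{\lambda G_N(0)}\big)^2\int_{\bbR^d}e^{-\lambda|x|^2/N}dx .$$
With $\lambda=1/(CN^\alpha)$, Theorem~\ref{thm:2} implies that $a_{2N}\le2a_N+CN^\alpha\log N$ for $N\ge2$. Iterating along $N,2N,4N,\dots$ and using $\alpha<1$, we obtain $gN\le a_N+CN^\alpha\log N$. \qed

\subsection{An equipartition principle}

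We now make Step 2 precise. The difficulty is that the maximal path keeps changing on small scales while the environment is bent. To get around it, we bend with one profile and measure the bending with a slightly different one, chosen so that these changes are not seen. Fix an integer $k\ge4$.

\begin{definition}
A {\em triple} is a family $T=(I_1,I_2,I_3)$ of intervals $I_j=\{l_j,\dots,r_j\}\subset\{1,\dots,n\}$ of the same cardinality $s$, such that $l_2-l_1\ge ks$ and $l_3-l_2\ge ks$. Its gap is $\Gamma_T:=\min_j\Gamma_{I_j}$.
\end{definition}

The {\em tent} with corners $t_1<t_2<t_3$ is the non-negative normalized profile which vanishes outside $(t_1,t_3)$ and is affine on $[t_1,t_2]$ and on $[t_2,t_3]$. The associated bending is a linear combination of $\pi_{t_1},\pi_{t_2},\pi_{t_3}$. Given a triple, let
$$\varphi\text{ be the tent with corners }l_1,r_2,l_3,\qquad \varphi'\text{ the tent with corners }r_1,l_2,r_3 .$$
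With $L=l_2-l_1$, $L'=l_3-l_2$ and $r=s-1$, a direct computation gives
\begin{equation}\label{eq:angle}
\langle\varphi,\varphi'\rangle=\frac{L+L'+r}{L+L'}\sqrt{\frac{(L-r)(L'-r)}{(L+r)(L'+r)}}\ \ge\ \frac{k-1}{k+1}\ \ge\ 1-\frac2k .
\end{equation}
Write $X=X_\varphi$ and $X'=X_{\varphi'}$, and introduce
$$Y:=\max_\pi\Big[W_\pi+\frac1{2k}\max\{|X(\pi)|^2,|X'(\pi)|^2\}\Big]-H\ \ge0 .$$
By definition, every path satisfies
\begin{equation}\label{eq:XY}
\max\{|X(\pi)|^2,|X'(\pi)|^2\}\le2k\,(Y+H-W_\pi),
\end{equation}
while Proposition~\ref{prop:bend} with $\kappa=1/k$ gives
\begin{equation}\label{eq:Ymgf}
\bbE e^{\lambda(Y+H-\bbE H)}\le2\,(1-1/k)^{-d/2}e^{\Psi_n(\lambda)} .
\end{equation}

\begin{lemma}[equipartition principle]\label{lem:equi}
Let $F:[0,\infty)\to[0,\infty)$ be continuous, non-decreasing and piecewise $C^1$, with $F(0)=0$ and with a right derivative $F'$ of at most polynomial growth. For every boundary condition, every triple $T$ and every $\mu\ge0$,
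$$\Big(1-\frac2k\Big)\,d\ \bbE_\mu[F(\Gamma_T)]\le2k\ \bbE_\mu\big[\mu F(\Gamma_T)\,Y+4F'(\Gamma_T)(Y+\Gamma_T)\big].$$
\end{lemma}

\begin{proof}
Note that $2H-\Gamma_T$ is the maximum of $W_\pi+W_{\pi'}$ over the pairs of paths which are disjoint on at least one of $I_1,I_2,I_3$. Let $(\sigma,\sigma')$ be a measurably chosen optimal pair. Both paths have weight at least $H-\Gamma_T$.

Fix $1\le i\le d$. Define
$$\Phi_i(\omega):=e^{\mu H}F(\Gamma_T)\,X^i(\gamma),\qquad \omega_z:=\tau_{\varphi',ze_i}\,\omega\quad(z\in\bbR),$$
and identify the paths of $\omega_z$ with those of $\omega$. By \eqref{eq:shear}, the weight of $\pi$ in $\omega_z$ is $W_\pi-zX'^i(\pi)-z^2/2$. For $z$ in a bounded interval, only finitely many paths can be maximal or belong to an optimal pair. Thus $H(\omega_z)+z^2/2$ and $\Gamma_T(\omega_z)$ are continuous and piecewise affine in $z$. By Fubini's theorem, almost surely the maximal path is unique for almost every $z$. It is then unique and locally constant outside a discrete set of values of $z$.

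\medbreak\noindent{\bf Claim} {\em Almost surely, $z\mapsto\Phi_i(\omega_z)$ has no jumps.}

\medbreak\noindent{\em Proof of the Claim.} Suppose that the maximal path changes from $\pi^-$ to $\pi^+$ at $z_0$. If $\Gamma_T(\omega_{z_0})=0$, there is no jump because $F(0)=0$. Otherwise $\pi^-$ and $\pi^+$, which are both maximal in $\omega_{z_0}$, meet at some time $u_j\in I_j$ for each $j$. Let $\pi$ follow $\pi^-$ on $[0,u_1]\cup[u_2,u_3]$ and $\pi^+$ on $[u_1,u_2]\cup[u_3,n+1]$. In $\omega_{z_0}$, the weights of $\pi$ and of the path making the opposite choices add up to $2H$, so that $\pi$ is maximal there.

The corners $l_1,r_2,l_3$ of $\varphi$ belong to $[0,u_1]\cup[u_2,u_3]$, and the corners $r_1,l_2,r_3$ of $\varphi'$ belong to $[u_1,u_2]\cup[u_3,n+1]$. Hence
$$X(\pi)=X(\pi^-)\qquad\text{and}\qquad X'(\pi)=X'(\pi^+).$$
By the second equality, $\pi$ and $\pi^+$ have the same weight in $\omega_z$ for every $z$. Uniqueness to the right of $z_0$ forces $\pi=\pi^+$. The first equality now reads $X(\pi^+)=X(\pi^-)$, and there is no jump. $\square$

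\medbreak
Measure from now on the bendings in the current environment $\omega_z$. The weight of a path $\pi$ then has derivative $-X'^i(\pi)$ in $z$, and $X^i(\pi)$ has derivative $\langle\varphi,\varphi'\rangle$. At a point where a finite maximum of smooth functions is differentiable, its derivative is that of any function achieving the maximum. Therefore, for almost every $z$, the derivative of $\Phi_i(\omega_z)$ equals $Z_i(\omega_z)$, where
\begin{align*}
Z_i:=e^{\mu H}\Big(&F(\Gamma_T)\langle\varphi,\varphi'\rangle-\mu F(\Gamma_T)X^i(\gamma)X'^i(\gamma)\\
&-F'(\Gamma_T)X^i(\gamma)\big[2X'^i(\gamma)-X'^i(\sigma)-X'^i(\sigma')\big]\Big).
\end{align*}
By the Claim, $\Phi_i(\omega_1)-\Phi_i(\omega_0)=\int_0^1Z_i(\omega_z)\,dz$. Since all the $\omega_z$ have the same law, taking expectations gives $\bbE Z_i=0$. Summing over $i$, we obtain
\begin{align*}
d\,\langle\varphi,\varphi'\rangle\,\bbE_\mu[F(\Gamma_T)]=\bbE_\mu\Big[&\mu F(\Gamma_T)\,X(\gamma)\cdot X'(\gamma)\\
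&+F'(\Gamma_T)\,X(\gamma)\cdot\big(2X'(\gamma)-X'(\sigma)-X'(\sigma')\big)\Big].
\end{align*}
It remains to use \eqref{eq:angle} on the left, and the Cauchy--Schwarz inequality in $\bbR^d$ together with \eqref{eq:XY} on the right.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}

We choose the parameters as follows:
$$k:=\lfloor d^{1/13}\rfloor,\qquad J:=k\lceil\log_2k\rceil,\qquad p:=k^{4.2},\qquad A:=k^{6.4},\qquad K:=k^{10.8}.$$
Thus $\alpha=20/k$ and $2^{\alpha J}\ge k^{20}$. As $d\to\infty$,
\begin{equation}\label{eq:param}
k^2J^2=o(p),\qquad kJp=o(A),\qquad pA=o(K),\qquad k^2K=o(d).
\end{equation}
Since $20\log2>13$, we also have $1/2\le2^{-\alpha}\le1-13/k$ for $d$ large. The constant $d_0$ is chosen so that this, and the finitely many numerical consequences of \eqref{eq:param} used below, hold for $d\ge d_0$. None of them involves $\rho$ or the weights.

Set $\lambda_n:=c_0n^{-\alpha}$, where $c_0>0$ will be small. Our goal is to prove that for every power of two $n$,
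\begin{equation}\label{eq:goal}
U_n\le A/\lambda_n\qquad\text{and}\qquad\Psi_n(\lambda_n)\le K .
\end{equation}
The induction step uses three lemmas, which we state together before proving them. In all three, $n>2^J$ is a power of two and the boundary condition is arbitrary. For $0\le j\le J$, cut $\{1,\dots,n\}$ into $2^j$ intervals of equal size, called {\em blocks of generation $j$}. Let $\mathcal L$ be the set of blocks of generation $J$, and $\mathcal T$ the set of triples made of three blocks of the same generation. Note that $\mathcal L$ has $2^J$ elements and $\mathcal T$ at most $2^{4J}$.

The first lemma is deterministic. It bounds the full gap by the gaps of triples, up to a few blocks which are so short that the induction hypothesis takes care of them.

\begin{lemma}\label{lem:cover}
One has $\displaystyle\Gamma\le4kJ\max_{T\in\mathcal T}\Gamma_T+2k\max_{I\in\mathcal L}\Gamma_I$.
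\end{lemma}

The second lemma bounds the gap of a triple under $\bbP$. Its conclusion involves neither $A$ nor $K$, and this is where the dimension is used.

\begin{lemma}\label{lem:plain}
Let $\lambda>0$ be such that $U_n\le2A/\lambda$ and $\Psi_n(\lambda)\le2K$. Then $\|\Gamma_T\|_p\le32p/\lambda$ for every triple $T$.
\end{lemma}

The third lemma does the same under a tilt only slightly weaker than $\lambda$.

\begin{lemma}\label{lem:tilt}
Let $\lambda>0$ be such that $\Psi_n(\lambda)\le2K$, and set $\mu:=2^{-\alpha}\lambda$. Then, for every triple $T$,
$$\bbP_\mu\big(\Gamma_T\ge5kJ/\lambda\big)\le3e^{-5J}.$$
\end{lemma}

For the last two lemmas, observe that if $\Psi_n(\lambda)\le2K$, then \eqref{eq:Ymgf} gives
\begin{equation}\label{eq:D}
\bbE e^{\lambda(Y+H-\bbE H)}\le e^D,\qquad\text{where }D:=\frac d{2k}\Big(1+\frac2k\Big).
\end{equation}
Indeed, $-\log(1-1/k)\le1/k+1/k^2$, and $\log2+2K\le d/(2k^2)$ by \eqref{eq:param}.

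\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Set $x:=\max_{T\in\mathcal T}\Gamma_T$, and call a block $I$ {\em heavy} if $\Gamma_I>x$. Each generation contains at most $2k$ heavy blocks. Otherwise the first, the $(k+1)$-th and the $(2k+1)$-th of them would form a triple with gap larger than $x$.

Starting from $\{1,\dots,n\}$, keep splitting in two every heavy block of generation less than $J$. The final partition contains at most $2k$ heavy blocks, all in $\mathcal L$. Each of its other blocks is either $\{1,\dots,n\}$ itself or one half of a heavy block of generation less than $J$, so that there are at most $4kJ$ of them. Apply Proposition~\ref{prop:menger} to this partition.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plain}]
Lemma~\ref{lem:equi} with $\mu=0$ and $F(s)=s^p$ gives
$$\tfrac d2\,\bbE[\Gamma_T^p]\le8kp\,\bbE[\Gamma_T^{p-1}Y]+8kp\,\bbE[\Gamma_T^p].$$
Since $8kp\le d/4$, H\"older's inequality implies that
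\begin{equation}\label{eq:GY}
\|\Gamma_T\|_p\le\frac{32kp}d\,\|Y\|_p .
\end{equation}
By \eqref{eq:D}, the variable $\lambda(Y+H-\bbE H)-D$ is stochastically dominated by a standard exponential variable, whose $L^p$ norm is at most $p$. By Proposition~\ref{prop:BK}, $\lambda\|H-\bbE H\|_p\le20pA$. Since $Y\ge0$, we conclude that
$$\lambda\|Y\|_p\le D+p+20pA\le d/k .$$
Inserting this into \eqref{eq:GY} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tilt}]
Set
$$\theta:=\frac\lambda k,\qquad x:=\frac{5kJ}\lambda,\qquad y:=\frac d{2k\lambda}\Big(1+\frac3k\Big).$$
We first check that $Y$ rarely exceeds $y$. Jensen's inequality, used in both the numerator and the denominator, and \eqref{eq:D} give
$$\bbE_\mu e^{\mu Y}=\frac{\bbE e^{\mu(Y+H-\bbE H)}}{\bbE e^{\mu(H-\bbE H)}}\le e^{\mu D/\lambda}.$$
Since $\mu\ge\lambda/2$ and $\lambda y-D=d/(2k^2)$, it follows that
\begin{equation}\label{eq:excess}
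\lambda\,\bbE_\mu[(Y-y)_+]\le2\,\bbE_\mu e^{\mu(Y-y)}\le2e^{-d/(4k^2)} .
\end{equation}

We apply Lemma~\ref{lem:equi} to $F(s):=e^{\theta\min\{s,x\}}-1$. This function satisfies $F'(s)=\theta(F(s)+1){\bf 1}_{s<x}$ and $F+1\le e^{5J}$. Note also that
$$\mu+4\theta\le\Big(1-\frac9k\Big)\lambda\qquad\text{and}\qquad2k(y+x)\le\Big(1+\frac4k\Big)\frac d\lambda,$$
the second inequality being equivalent to $10k^3J\le d$. Writing $F$ and $F'$ for their values at $\Gamma_T$, we have
\begin{align*}
\mu FY+4F'\,(Y+\Gamma_T)&\le\big((\mu+4\theta)F+4\theta\big)(Y+x)\\
&\le\big((\mu+4\theta)F+4\theta\big)(y+x)+\lambda e^{5J}(Y-y)_+ .
\end{align*}
Lemma~\ref{lem:equi} and \eqref{eq:excess} therefore yield
\begin{align*}
\Big(1-\frac2k\Big)d\,\bbE_\mu F&\le\Big(1-\frac9k\Big)\Big(1+\frac4k\Big)d\,\bbE_\mu F+\frac4k\Big(1+\frac4k\Big)d+4k\,e^{5J-d/(4k^2)}\\
&\le\Big(1-\frac5k\Big)d\,\bbE_\mu F+\frac{6d}k .
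\end{align*}
Hence $\bbE_\mu F\le2$. Since $F+1=e^{5J}$ on the event $\{\Gamma_T\ge x\}$, the result follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Proposition~\ref{prop:sub}, $U_n\le nU_1$ and $\Psi_n(\lambda)\le Cn\lambda$. We may therefore fix $c_0$ so small that \eqref{eq:goal} holds for $n\le2^J$. Let $n>2^J$ be a power of two, and assume \eqref{eq:goal} for all smaller powers of two. Set
$$\lambda:=\lambda_{n/2},\qquad\mu:=\lambda_n=2^{-\alpha}\lambda,\qquad s:=2^{-J}n,$$
so that $\lambda_s\ge k^{20}\mu$. Proposition~\ref{prop:sub} gives $U_n\le2A/\lambda$ and $\Psi_n(\lambda)\le2K$, so that Lemmas~\ref{lem:plain} and~\ref{lem:tilt} apply. Fix a boundary condition.

\medbreak
We start with the bound on $U_n$. For $I\in\mathcal L$, conditioning on the layers outside $I$ shows that $\|\Gamma_I\|_p\le U_s\le k^{-20}A/\mu$. Since $p\ge4J$, the maximum of at most $2^{4J}$ non-negative variables has $L^p$ norm at most twice the largest of their norms. Lemmas~\ref{lem:cover} and~\ref{lem:plain} thus give
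\begin{equation}\label{eq:first}
\|\Gamma\|_p\le\frac{256\,kJp}\lambda+\frac{4k^{-19}A}\mu\le\frac A\mu,
\end{equation}
where we used \eqref{eq:param}. This is the first half of \eqref{eq:goal}.

\medbreak
For the second half, we first bound $\Gamma$ under $\bbP_\mu$. Let $I\in\mathcal L$, and condition on the layers outside $I$. The conditional law of the layers in $I$ under $\bbP_\mu$ has a density with respect to their law under $\bbP$, and the second moment of this density is at most $e^{\Psi_s(2\mu)}$. By \eqref{eq:convex} and the induction hypothesis, $\Psi_s(2\mu)\le2k^{-20}K\le1$. The Cauchy--Schwarz and Markov inequalities give
$$\bbP_\mu\big(\Gamma_I>e\,k^{-20}A/\mu\big)\le e^{(1-p)/2}.$$
We combine this with Lemmas~\ref{lem:cover} and~\ref{lem:tilt} and a union bound. Outside an event of $\bbP_\mu$-probability at most $3\cdot2^{4J}e^{-5J}+2^Je^{(1-p)/2}\le1/2$, we have
$$\mu\Gamma\le20k^2J^2+2e\,k^{-19}A\le p-2 .$$
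In particular, $\bbE_\mu e^{-\mu\Gamma}\ge\frac12e^{2-p}$.

Set $b:=\bbE H+e\,\|H-\bbE H\|_p$, so that $\bbP(H>b)\le e^{-p}$. If $H'$ is an independent copy of $H$, then $e^{\mu\min\{H,H'\}}\le e^{\mu b}+e^{\mu H}{\bf 1}_{H'>b}$. Using \eqref{eq:BK}, we obtain
$$\tfrac12e^{2-p}\,\bbE e^{\mu H}\le\bbE e^{\mu(H-\Gamma)}\le\bbE e^{\mu\min\{H,H'\}}\le e^{\mu b}+e^{-p}\,\bbE e^{\mu H}.$$
Since $e^2/2-1\ge1$, this implies that $\bbE e^{\mu H}\le e^{p+\mu b}$. By Proposition~\ref{prop:BK}, \eqref{eq:first} and \eqref{eq:param},
$$\log\bbE e^{\mu(H-\bbE H)}\le p+e\,\mu\|H-\bbE H\|_p\le p+10e\,pA\le K .$$
The boundary condition was arbitrary, so that the induction is complete.

\medbreak
Finally, write an arbitrary $n$ as a sum of distinct powers of two. Proposition~\ref{prop:sub}, \eqref{eq:convex} and \eqref{eq:goal} give
$$U_n\le\sum_{2^j\le n}\frac A{\lambda_{2^j}}\le Cn^\alpha,\qquad
\Psi_n(\lambda_n)\le K\sum_{2^j\le n}\frac{\lambda_n}{\lambda_{2^j}}\le C .$$
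Since $p\ge4$, these are the first and third bounds of the theorem. The second follows from the bound on $U_n$ and Proposition~\ref{prop:BK}.
\end{proof}

\end{document}
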